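\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\Pp}{\mathcal P}

\begin{document}

\title[Exactly localized wavelets for rough coefficients]{Exactly localized wavelet bases for elliptic operators with rough coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every symmetric uniformly elliptic operator with bounded measurable coefficients, we construct an operator-adapted wavelet basis that has no localization error. Each wavelet is computed on a patch whose radius is a fixed multiple of its own mesh size. It solves the global problem exactly, for a square-integrable source supported in that patch. After scaling, the wavelets form a Riesz basis of $L^2$, of $H^1_0$, and of the domain of the operator. The associated Galerkin method converges with any prescribed order. With $N$ unknowns, its matrix has $O(N)$ nonzero entries and a bounded condition number, and a collocation variant reaches the same accuracy in $O(N)$ operations per source. None of these bounds contains a logarithm of the mesh size. The construction is a localized orthogonal decomposition whose constraints are imposed on a mesh graded towards the patch boundary.
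\end{abstract}

\maketitle

{\tiny {\bf AMS subject classifications.} {\bf 65N12}, {\bf 65N30}, {\bf 65N55}, {\bf 42C40}}

\section{Introduction}

Polynomial finite elements can converge arbitrarily slowly for an elliptic equation whose coefficient is merely bounded and measurable \cite{BO00}. Numerical homogenization restores the optimal rates by computing the basis from the coefficient; see \cite{AHP21,OS19}. For the known methods, the cost per unknown grows as the mesh size $H$ tends to zero. Much of the work in the field aims at making this overhead small.

Single-level methods incur it in one of two ways. Spectral generalized finite elements \cite{BL11} and the AL basis \cite{GGS12} keep supports of size $H$ and increase the number of functions per node. The Localized Orthogonal Decomposition (LOD) \cite{MP14,Mai21} keeps this number fixed and truncates its basis functions after about $|\log H|$ element layers. The Super-Localized Orthogonal Decomposition (SLOD) of Hauck and Peterseim \cite{HP23} searches for piecewise polynomial sources whose responses are as local as possible. Its analysis rests on a decay conjecture and on the assumption that these sources form a Riesz basis. Freese, Hauck, Keil, and Peterseim \cite{FHKP24} obtained a stable variant by means of a partition of unity. Their experiments led them to suggest that a local, or nearly local, basis might exist for large polynomial degrees.

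Recently, Jin \cite{Jin26} and Hauck, Ma, and Peterseim \cite{HMP26} proved the conjectured $n$-width bound for operator-harmonic functions, and the latter deduced the SLOD decay conjecture for interior Cartesian patches. These rates correspond to $|\log H|^{d-1}$ functions per node, or to $|\log H|^{(d-1)/d}$ layers if stability is assumed. In the opposite direction, Ye \cite{Ye26} showed that no deterministic construction converges uniformly over all coefficients if it uses boundedly many functions per element, each supported in and computed from boundedly many layers of size $H$.

Multilevel versions of the LOD are known as gamblets or operator-adapted wavelets \cite{Owh17,OS19,FP20,SSO21}. They are globally supported and are truncated after a number of layers that grows with the required accuracy. Storage and solution costs are therefore linear only up to powers of a logarithm. The hierarchical SLOD \cite{GMPZ24} looks for wavelets with local sources and vanishing flux through the patch boundary, and attains this approximately.

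This paper shows that exact locality and stability can be achieved together, for every coefficient. Fix a polynomial degree $p$ and an oversampling parameter $\ell$ of order $\sqrt\kappa\log(2\kappa)$, where $\kappa$ is the contrast. We construct wavelets $\psi_\lambda$, independent of any target accuracy, with the following properties.
\begin{enumerate}
\item A wavelet of level $j$ is supported in a ball of radius $2\ell\,2^{-j}$ and depends on the coefficient in that ball only. It is the exact global response to an $L^2$ source $g_\lambda$ supported in the same ball (Theorem~\ref{t:exact}).
\item After scaling, the wavelets form a Riesz basis of $H^1_0(\Omega)$ and of $L^2(\Omega)$, and their sources form a Riesz basis of $L^2(\Omega)$ (Theorem~\ref{t:riesz}).
\item The $N\approx H^{-d}$ wavelets down to the scale $H$ give the energy error $O(H^{s+1})$ for sources in $H^s$, $0\le s\le p+1$ (Theorem~\ref{t:error}). Nonlinear approximation retains this rate in $N$ for more singular sources (Theorem~\ref{t:nterm}).
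\item The stiffness matrix has $O(N)$ nonzero entries without any compression, and its condition number is bounded (Theorem~\ref{t:sparse}). An approximation of optimal order is computed with $O(N)$ operations and $O(N)$ stored numbers (Theorem~\ref{t:solver}).
\end{enumerate}

The underlying observation is simple. LOD basis functions decay by a fixed factor per layer of elements, whatever the size of these elements. A mesh that is graded geometrically towards the patch boundary has infinitely many layers within a finite distance. The function then vanishes to high order at the patch boundary, and so does its flux. In general, no fixed finite mesh can produce this effect, whatever the polynomial degree (Proposition~\ref{p:nec}).

Several ingredients are borrowed. The constrained energy minimization and the bubble functions are those of \cite{Owh17,FP20,Mai21}. The decay proof uses weights in the manner of Agmon \cite{Agm82}, and the norm equivalences follow the pattern of \cite{Dah96}. Exact locality has been obtained before from the finite speed of wave propagation, in the finite range decompositions of Bauerschmidt \cite{Bau13} and in the compactly supported frames of Dekel, Kerkyacharian, Kyriazis, and Petrushev \cite{DKKP14}. Those constructions give redundant representations. To our knowledge, a compactly supported basis with properties (1)--(4) is new.

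The scope of the results is as follows. As in any wavelet basis, the few coarse functions have large supports, which is why Ye's obstruction does not apply. The total volume of the patch problems is $O(|\log H|)$, so the linear bound in (4) concerns the online stage. The constants depend polynomially on the contrast. We assume that the patch problems are solved exactly, and we report no numerical experiments.

Sections~\ref{s:model} and~\ref{s:prelim} fix the setting, and Section~\ref{s:method} defines the method. Exact localization is proved in Section~\ref{s:loc}, and stability and convergence in Section~\ref{s:stab}. Section~\ref{s:impl} treats complexity and the reduction to finite patch meshes.

\section{Model problem}\label{s:model}

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain, and let $A$ be a measurable field of symmetric matrices on $\Omega$. After division by its lower ellipticity bound, it satisfies
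\[
|\xi|^2\le A(x)\xi\cdot\xi\le\kappa|\xi|^2\qquad\text{for almost all }x\in\Omega\text{ and all }\xi\in\mathbb R^d.
\]
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$, and add a subscript when the integration is restricted to a subset. On $\V=H^1_0(\Omega)$, set
\[
a(u,v)=(A\nabla u,\nabla v),\qquad \|v\|_a=a(v,v)^{1/2}.
\]
Given $f\in L^2(\Omega)$, we seek $u\in\V$ with
\begin{equation}\label{e:pde}
a(u,v)=(f,v)\qquad\text{for all }v\in\V.
\end{equation}
The form $a$ induces an isomorphism $\A\colon\V\to H^{-1}(\Omega)$. We use the dual norm $\|g\|_{H^{-1}}=\sup_{v\in\V}\langle g,v\rangle/\|\nabla v\|$. The domain $\operatorname{dom}\A=\A^{-1}L^2(\Omega)$ carries the norm $\|\A v\|$.

\section{Preliminaries}\label{s:prelim}

Let $\T_0$ be a conforming simplicial or Cartesian mesh of $\Omega$. Let $\T_1,\T_2,\dots$ be its conforming, uniformly shape-regular dyadic refinements, in which each element has $2^d$ children. We rescale $\Omega$ so that $\operatorname{diam}\Omega\le1$ and every $T\in\T_j$ has diameter at most $H_T=H_j=2^{-j}$. Then $T$ contains a ball of radius $\rho H_j$, with $\rho>0$ independent of $j$.

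Fix $p\in\mathbb N_0$. Throughout, $C$ denotes a quantity of the form $C'\kappa^m$, where $C'$ and $m$ depend only on $d$, $p$, and $\T_0$. In particular, $C$ is independent of all levels and of the oversampling parameter.

\subsection{Discontinuous multiwavelets}
Let $\Pi_T$ be the $L^2(T)$-projection onto polynomials of degree at most $p$. Let $\Pp_j$ be the space of $\T_j$-piecewise polynomials of that degree, $\Pi_j$ the $L^2$-projection onto $\Pp_j$, and $\Pi_{-1}=0$. The Poincar\'e inequality on convex sets and Friedrichs' inequality give, for $v\in\V$ and $j\ge0$,
\begin{equation}\label{e:poinc}
\|v-\Pi_Tv\|_T\le H_T\|\nabla v\|_T,\qquad \|(1-\Pi_{j-1})v\|\le2H_j\|\nabla v\|.
\end{equation}
Write $\|f\|_s$ for the broken $H^s$-norm of $f$ on $\T_0$. By the Bramble--Hilbert lemma,
\begin{equation}\label{e:BH}
\|(1-\Pi_{j-1})f\|\le CH_j^s\|f\|_s,\qquad s=0,\dots,p+1.
\end{equation}

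Following Alpert \cite{Alp93}, we choose elementwise an orthonormal basis $\{\theta_\lambda:\lambda\in\I_j\}$ of $(\Pi_j-\Pi_{j-1})L^2(\Omega)$. Each $\theta_\lambda$ is supported in one element $T_\lambda\in\T_{\max\{j-1,0\}}$, whose barycenter we call $x_\lambda$. For $p=0$, this is the Haar basis. We write $|\lambda|=j$ for $\lambda\in\I_j$.

\subsection{Bubble functions}
For every element $T$, there is a linear map $\B_T\colon L^2(T)\to H^1_0(T)$ with
\begin{equation}\label{e:bubble}
\B_T=\B_T\Pi_T,\qquad \Pi_T\B_T=\Pi_T,\qquad H_T\|\nabla\B_Tv\|_T\le C_{\rm b}\|v\|_T,
\end{equation}
where $C_{\rm b}$ depends only on $d$, $p$, and $\rho$; cf.~\cite{Mai21}. Indeed, let $\beta_T$ be the standard quadratic bump on the inscribed ball. Set $\B_Tv=\beta_Tr$, where $r$ is the polynomial of degree at most $p$ with $\Pi_T(\beta_Tr)=\Pi_Tv$. The bound follows by scaling and the equivalence of norms on polynomials. We extend $\B_Tv$ by zero.

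\section{Multi-scale method}\label{s:method}

\subsection{Graded patches}
Fix an oversampling parameter $\ell\ge6$. For $\lambda\in\I_j$, define
\[
R_j=2\ell H_j,\qquad \delta_\lambda(x)=\max\{R_j-|x-x_\lambda|,0\},\qquad \omega_\lambda=\{x\in\Omega:\delta_\lambda(x)>0\}.
\]
On the patch $\omega_\lambda$, we use the weight $\varrho_\lambda=R_j/\delta_\lambda\ge1$.

Call $T\in\T_k$, $k\ge j$, admissible if $\delta_\lambda\ge\ell H_k$ on $T$. Let $\M_\lambda$ be the set of maximal admissible elements. Up to a null set, this is a countable partition of $\omega_\lambda$ of Whitney type. An element of $\M_\lambda$ either has level $j$ or has an inadmissible parent. Since $\delta_\lambda$ is $1$-Lipschitz, this gives
\begin{equation}\label{e:whit}
\ell H_T\le\delta_\lambda\le(2\ell+2)H_T\qquad\text{on every }T\in\M_\lambda.
\end{equation}
The elements of $\T_j$ inside $T_\lambda$ belong to $\M_\lambda$. For $k\ge j$, let $Z_{\lambda,k}$ be the union of the elements of $\M_\lambda$ of level greater than $k$. By \eqref{e:whit},
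\begin{equation}\label{e:Z}
\delta_\lambda\le(\ell+1)H_k\quad\text{and}\quad\varrho_\lambda\ge(4/3)^{k-j+1}\qquad\text{on }Z_{\lambda,k}.
\end{equation}

\subsection{Local basis functions}
The fine-scale space of the patch is the closed subspace
\[
\W_\lambda=\{w\in\V: w=0\text{ a.e.\ outside }\omega_\lambda,\ \ \Pi_Tw=0\text{ for all }T\in\M_\lambda\}.
\]
Put $b_\lambda=H_j\sum_{T\in\T_j}\B_T\theta_\lambda$, so that $\|\nabla b_\lambda\|\le C_{\rm b}$. The wavelet $\psi_\lambda$ is the element of least energy in $b_\lambda+\W_\lambda$. Equivalently,
\begin{equation}\label{e:psi}
\psi_\lambda-b_\lambda\in\W_\lambda,\qquad a(\psi_\lambda,w)=0\quad\text{for all }w\in\W_\lambda.
\end{equation}
Every element of $\M_\lambda$ lies in an element of $\T_j$, so
\begin{equation}\label{e:mom}
\Pi_j\psi_\lambda=H_j\theta_\lambda,\qquad\Pi_{j-1}\psi_\lambda=0.
\end{equation}
The source $g_\lambda$ is the Lagrange multiplier of the constraints. It vanishes outside $\omega_\lambda$. On each $T\in\M_\lambda$, it is the polynomial of degree at most $p$ with
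\begin{equation}\label{e:g}
(g_\lambda,v)_T=a(\psi_\lambda,\B_Tv)\qquad\text{for all }v\in L^2(T).
\end{equation}
Both $\psi_\lambda$ and $g_\lambda$ depend on $A|_{\omega_\lambda}$ only, and all patch problems are independent of each other.

\subsection{Global approximation space}
For $H=H_J$, set
\[
\V_H=\operatorname{span}\{\psi_\lambda:|\lambda|\le J\},\qquad N=\dim\Pp_J\approx H^{-d}.
\]
By \eqref{e:mom}, the matrix of $\Pi_J\colon\V_H\to\Pp_J$ is block triangular with diagonal blocks $H_j\,\mathrm{Id}$. Hence this map is bijective, and $\dim\V_H=N$. The Galerkin approximation $u_H\in\V_H$ is defined by
\begin{equation}\label{e:gal}
a(u_H,v)=(f,v)\qquad\text{for all }v\in\V_H.
\end{equation}

\section{Localization analysis}\label{s:loc}

\subsection{Decay towards the patch boundary}
On a graded mesh, the exponential decay per layer becomes algebraic decay of high order in the distance $\delta_\lambda$.

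\begin{lemma}[Weighted energy bound]\label{l:decay}
There is $\eta_0\in(0,1]$, depending only on $d$, $p$, and $\rho$, such that with $\eta=\eta_0\kappa^{-1/2}$ and $\gamma=\eta\ell$,
\[
\|\varrho_\lambda^{\gamma}\nabla\psi_\lambda\|_{\omega_\lambda}\le C\qquad\text{for all }\lambda.
\]
\end{lemma}

\begin{proof}
We drop the index $\lambda$ and put $z=\psi-b\in\W$. For $\varepsilon>0$, the weight $w=(R_j/\max\{\delta,\varepsilon\})^\gamma$ is bounded and Lipschitz. On $T\in\M$, we have $|\nabla\log w|\le\gamma/\delta\le\eta/H_T$ by \eqref{e:whit}. Since $\eta\le1$, it follows that
\begin{equation}\label{e:osc}
w(x)\le \mathrm e\,w(y),\qquad|w(x)^2-w(y)^2|\le7\eta\,w(y)^2\qquad\text{for }x,y\in T.
\end{equation}
Fix $y\in T$. Because $\Pi_Tz=0$, we have $\|z\|_T\le H_T\|\nabla z\|_T$ and $\B_T(w^2z)=\B_T\big((w^2-w(y)^2)z\big)$. Therefore
\[
\|z\nabla(w^2)\|_T+\|\nabla\B_T(w^2z)\|_T\le(2\mathrm e^2+7C_{\rm b})\,\eta\,w(y)^2\|\nabla z\|_T.
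\]
The bubbles have disjoint supports, so the series in
\[
v=w^2z-\sum_{T\in\M}\B_T(w^2z)
\]
converges in $\V$, and $v\in\W$. Moreover, $\nabla v=w^2\nabla z+r$ with
\[
\|w^{-1}r\|\le C_1\eta\|w\nabla z\|,\qquad C_1=\mathrm e^2(2\mathrm e^2+7C_{\rm b}).
\]
Choose $\eta_0=1/(2C_1)$, and put $X=\|wA^{1/2}\nabla z\|$ and $Y=\|wA^{1/2}\nabla b\|$. Then $\|w^{-1}A^{1/2}r\|\le X/2$. The identity $a(z+b,v)=0$ from \eqref{e:psi} now gives
\[
X^2\le\tfrac12X^2+\tfrac32XY,\qquad\text{that is,}\qquad X\le3Y.
\]
On the support of $b$, we have $\delta\ge(1-1/\ell)R_j$, and hence $w\le(1-1/\ell)^{-\ell}\le4$. Consequently, $\|w\nabla\psi\|\le X+Y\le16\sqrt\kappa\,C_{\rm b}$. Letting $\varepsilon\to0$ proves the claim.
\end{proof}

Define
\[
q=(3/4)^{\gamma/2}.
\]
From now on, we assume that
\begin{equation}\label{e:ell}
\ell\ge C_*\sqrt\kappa\,\log(2\kappa).
\end{equation}
Since $q$ decays exponentially in $\ell/\sqrt\kappa$, any given inequality of the form $C\ell^mq\le1$ follows from \eqref{e:ell} if $C_*$ is large enough. We use finitely many such inequalities. We fix $C_*$, depending only on $d$, $p$, and $\T_0$, so that all of them hold and so that $\ell\ge6$, $\gamma\ge4$, and $2^{p+d+3}q\le1$.

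\subsection{Vanishing of the localization error}

\begin{theorem}[Exact localization]\label{t:exact}
For every $\lambda\in\I_j$, the source $g_\lambda$ belongs to $L^2(\Omega)$ and satisfies
\begin{equation}\label{e:gdecay}
H_j\|\varrho_\lambda^{\gamma-1}g_\lambda\|_{\omega_\lambda}\le C.
\end{equation}
The function $\psi_\lambda$ solves the global problem with this source:
\[
a(\psi_\lambda,v)=(g_\lambda,v)\qquad\text{for all }v\in\V.
\]
\end{theorem}

\begin{proof}
We again drop the index. Taking $v=g$ in \eqref{e:g} gives $\|g\|_T\le\kappa C_{\rm b}H_T^{-1}\|\nabla\psi\|_T$. By \eqref{e:whit}, we have $H_j/H_T\le2\varrho$ on $T$. As in \eqref{e:osc}, the weight $\varrho^{\gamma-1}$ varies on $T$ by a factor of at most $\mathrm e$. Hence
\[
H_j\|\varrho^{\gamma-1}g\|_T\le C\|\varrho^\gamma\nabla\psi\|_T,
\]
and \eqref{e:gdecay} follows from Lemma~\ref{l:decay}.

Let $v\in\V$ and $\chi=\min\{1,\max\{\delta/\varepsilon-1,0\}\}$. By \eqref{e:whit}, the function $\chi v$ is nonzero on finitely many elements of $\M$ only. Moreover, $\chi v-\sum_{T\in\M}\B_T(\chi v)\in\W$. Thus \eqref{e:psi} and \eqref{e:g} yield
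\[
a(\psi,\chi v)=\sum_{T\in\M}a\big(\psi,\B_T(\chi v)\big)=(g,\chi v).
\]
The right-hand side tends to $(g,v)$ as $\varepsilon\to0$. The function $(1-\chi)v$ vanishes where $\delta\ge2\varepsilon$, and $\nabla\psi=0$ almost everywhere outside $\omega$. Lemma~\ref{l:decay} therefore gives
\[
|a(\psi,(1-\chi)v)|\le C(2\varepsilon/R_j)^\gamma\big(\|\nabla v\|+\varepsilon^{-1}\|v\|\big).
\]
This tends to zero because $\gamma>1$.
\end{proof}

In particular, $g_\lambda$ is orthogonal to every $v\in\V$ that is $A$-harmonic in the patch. The quantity that controls the localization error in \cite{HP23,FHKP24} is thus zero for these sources. The next result shows that sources on a fixed finite mesh cannot achieve this in general, however large their degree. It is not used later.

\begin{proposition}[Finite meshes do not suffice]\label{p:nec}
For every $k$, there is a scalar coefficient with values in $\{1,2\}$ that has the following property. If $g$ is a $\T_k$-piecewise polynomial of any degree and $\A^{-1}g$ vanishes on one element of $\T_k$, then $g=0$.
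\end{proposition}

\begin{proof}
In the interior of each $T\in\T_k$, choose a smooth, compactly contained domain $U_T$ with connected complement, such that no nonzero polynomial vanishes on $\partial U_T$. Let $A=2$ on these inclusions and $A=1$ elsewhere.

Suppose that $\psi=\A^{-1}g$ vanishes on an element that shares a face with $T$. There is a polynomial $P$ with $-\Delta P=g|_T$ and zero Cauchy data on this face; it is a finite power series in the normal variable. The function $\psi-P\mathbf 1_T$ is harmonic across the face and vanishes on one side. By analyticity, $\psi=P$ in $T\setminus\overline{U_T}$. Testing the equation with $\phi\in H^1_0(T)$ now gives
\[
\big(\nabla(2\psi-P),\nabla\phi\big)_{U_T}=0.
\]
Every function in $H^1(U_T)$ extends to such a $\phi$, so $2\psi-P$ is constant in $U_T$. Its trace on $\partial U_T$ equals $P$. Hence $P$ is a constant polynomial, and its Cauchy data force $P=0$. Thus $\psi$ and $g$ vanish on $T$. We conclude by passing from neighbor to neighbor.
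\end{proof}

\section{Stability and error analysis}\label{s:stab}

For a sequence $c=(c_\lambda)$, let $c_j=(c_\lambda)_{\lambda\in\I_j}$ be its block of level $j$, and let $|\cdot|$ be the Euclidean norm. We write
\[
\Psi_jc_j=\sum_{\lambda\in\I_j}c_\lambda\psi_\lambda,\qquad G_jc_j=\sum_{\lambda\in\I_j}c_\lambda g_\lambda=\A\Psi_jc_j,
\]
and use the weighted norms
\[
|c|_t=\Big(\sum_j4^{jt}|c_j|^2\Big)^{1/2},\qquad|c|_{t,\infty}=\sup_j2^{jt}|c_j|.
\]

\subsection{Interaction between levels}
The sources of level $j$ are very close to piecewise polynomials on each finer mesh. This replaces the exact orthogonality between levels that gamblets enjoy.

\begin{lemma}[Estimates on one level]\label{l:level}
For all $k\ge j\ge0$,
\begin{align}
\tfrac12|c_j|\le\|\nabla\Psi_jc_j\|&\le C|c_j|,\qquad H_j\|G_jc_j\|\le C|c_j|,\label{e:L1}\\
H_j\|(1-\Pi_k)G_jc_j\|&\le Cq^{k-j+1}|c_j|,\label{e:L2}\\
\|(1-\Pi_k)G_jc_j\|_{H^{-1}}&\le Cq^{k-j+1}|c_j|.\label{e:L3}
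\end{align}
\end{lemma}

\begin{proof}
By \eqref{e:mom} and \eqref{e:poinc},
\[
H_j|c_j|=\|\Pi_j\Psi_jc_j\|\le\|\Psi_jc_j\|=\|(1-\Pi_{j-1})\Psi_jc_j\|\le2H_j\|\nabla\Psi_jc_j\|.
\]
For the upper bounds, note that $\varrho_\lambda(x)\ge\exp(|x-x_\lambda|/R_j)$ on $\omega_\lambda$. Hence
\[
\sum_{\lambda\in\I_j:\ x\in\omega_\lambda}\varrho_\lambda(x)^{-\gamma/2}\le\sum_{\lambda\in\I_j}\exp\Big(-\frac{\eta|x-x_\lambda|}{4H_j}\Big)\le C.
\]
If the functions $\phi_\lambda$ vanish outside $\omega_\lambda$, the pointwise Cauchy--Schwarz inequality gives
\begin{equation}\label{e:CS}
\Big\|\sum_{\lambda\in\I_j}c_\lambda\phi_\lambda\Big\|^2\le C\sum_{\lambda\in\I_j}c_\lambda^2\,\|\varrho_\lambda^{\gamma/4}\phi_\lambda\|_{\omega_\lambda}^2.
\end{equation}
The choices $\phi_\lambda=\nabla\psi_\lambda$ and $\phi_\lambda=g_\lambda$ complete the proof of \eqref{e:L1}.

Next, take $\phi_\lambda=g_\lambda\mathbf 1_{Z_{\lambda,k}}$. Then $g_\lambda-\phi_\lambda\in\Pp_k$. Using \eqref{e:Z}, \eqref{e:gdecay}, and $3\gamma/4\le\gamma-1$, we get
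\[
\|\varrho_\lambda^{\gamma/4}\phi_\lambda\|_{\omega_\lambda}\le q^{k-j+1}\|\varrho_\lambda^{3\gamma/4}g_\lambda\|_{\omega_\lambda}\le CH_j^{-1}q^{k-j+1}.
\]
Thus \eqref{e:CS} implies \eqref{e:L2}. Finally, \eqref{e:poinc} shows that
\begin{equation}\label{e:dual}
\|(1-\Pi_k)g\|_{H^{-1}}\le H_k\|(1-\Pi_k)g\|\qquad\text{for }g\in L^2(\Omega),
\end{equation}
which gives \eqref{e:L3}.
\end{proof}

Let $S=(a(\psi_\lambda,\psi_\mu))_{\lambda,\mu}$ be the infinite stiffness matrix, with level blocks $S_{jk}$. Write $S=D+E$, where $D$ is the block diagonal part.

\begin{lemma}[Stiffness matrix]\label{l:S}
For $|t|\le p+2$, the matrices $S$ and $S^{-1}$ are bounded by $C$ with respect to $|\cdot|_t$ and with respect to $|\cdot|_{t,\infty}$. Moreover,
\begin{equation}\label{e:spec}
\tfrac18|c|^2\le c\cdot Sc\le C|c|^2.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:L1}, the spectrum of each $S_{jj}$ lies in $[1/4,C]$. For $k>j$, Theorem~\ref{t:exact} and \eqref{e:mom} give
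\[
a(\Psi_jc_j,\Psi_kc_k)=\big((1-\Pi_{k-1})G_jc_j,\Psi_kc_k\big).
\]
By \eqref{e:L3}, \eqref{e:L1}, and symmetry, the spectral norms of the off-diagonal blocks satisfy
\begin{equation}\label{e:offd}
\|S_{jk}\|\le Cq^{|j-k|},\qquad j\ne k.
\end{equation}
By Young's convolution inequality, $E$ has norm at most $C\sum_{m\ge1}(2^{p+2}q)^m\le1/8$ in each of the norms considered. This proves \eqref{e:spec}, and the Neumann series $S^{-1}=\sum_{m\ge0}(-D^{-1}E)^mD^{-1}$ converges in each of these norms.
\end{proof}

\subsection{Riesz bases}

\begin{theorem}[Stability]\label{t:riesz}
Under \eqref{e:ell}, the following families are Riesz bases, with Riesz bounds between $C^{-1}$ and $C$:
\begin{enumerate}
\item[(i)] $\{\psi_\lambda\}$ in $\V$;
\item[(ii)] $\{2^{-|\lambda|}g_\lambda\}$ in $L^2(\Omega)$, and equivalently $\{2^{-|\lambda|}\psi_\lambda\}$ in $\operatorname{dom}\A$;
\item[(iii)] $\{2^{|\lambda|}\psi_\lambda\}$ in $L^2(\Omega)$.
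\end{enumerate}
Furthermore, the coefficients of the solution $u=\sum_\lambda c_\lambda\psi_\lambda$ of \eqref{e:pde} satisfy
\begin{equation}\label{e:coef}
|c_j|\le CH_j^{s+1}\|f\|_s,\qquad s=0,\dots,p+1.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: proof of \textup{(i)}.} The Riesz bounds are \eqref{e:spec}, so only completeness remains. Given $v\in\V$, let $v_J\in\V_{H_J}$ be the function with $\Pi_Jv_J=\Pi_Jv$. Denote its coefficients by $c$, and put $w=v-v_J$. Since $\Pi_Jw=0$, we obtain from \eqref{e:L3} and \eqref{e:spec} that
\[
|a(v_J,w)|=|((1-\Pi_J)\A v_J,w)|\le Cq|c|\,\|\nabla w\|\le\tfrac12\|v_J\|_a\|w\|_a.
\]
Hence $\|v_J\|_a^2+\|w\|_a^2\le2\|v\|_a^2$ and $\|w\|\le H_J\|\nabla w\|\le2H_J\|v\|_a$. So $v_J$ converges to $v$ weakly in $\V$. The closed span of the wavelets is weakly closed and therefore contains $v$.

\emph{Step 2: coefficients of a solution.} By (i), we have $Sc=y$ with $y_\lambda=(f,\psi_\lambda)$. Put $f_k=(\Pi_k-\Pi_{k-1})f$. If $v=\Psi_j\xi$ with $|\xi|=1$, then \eqref{e:mom}, \eqref{e:poinc}, and \eqref{e:L1} give
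\[
y_j\cdot\xi=\sum_{k\ge j}\big(f_k,(1-\Pi_{k-1})v\big)\le C\sum_{k\ge j}H_k\|f_k\|.
\]
Young's inequality yields $|y|_1\le C\|f\|$, and \eqref{e:BH} yields $|y|_{s+1,\infty}\le C\|f\|_s$. By Lemma~\ref{l:S}, we obtain \eqref{e:coef} and
\begin{equation}\label{e:anal}
|c|_1\le C\|f\|.
\end{equation}

\emph{Step 3: proof of \textup{(ii)}.} We claim that for every block $c_j$ and all $k$,
\begin{equation}\label{e:ao}
\|(\Pi_k-\Pi_{k-1})G_jc_j\|\le C\,2^{-|j-k|/2}\,2^j|c_j|.
\end{equation}
For $k>j$, this follows from \eqref{e:L2}. For $k\le j$, let $r\in\Pp_k$, and let $\zeta$ be the minimum of $1$ and $H_j^{-1}$ times the distance to $\bigcup_{T\in\T_k}\partial T$. Then $\zeta r\in\V$. The set $\{\zeta<1\}$ occupies a fraction at most $C2^{k-j}$ of each element of $\T_k$. Inverse estimates for polynomials therefore give
\[
\|(1-\zeta)r\|+H_j\|\nabla(\zeta r)\|\le C2^{(k-j)/2}\|r\|.
\]
Now \eqref{e:ao} follows from \eqref{e:L1} and the identity
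\[
(G_jc_j,r)=(G_jc_j,(1-\zeta)r)+a(\Psi_jc_j,\zeta r).
\]
By \eqref{e:ao} and Young's inequality, $\|\sum_jG_jc_j\|\le C|c|_1$ for every sequence $c$. Together with (i) and \eqref{e:anal}, this shows that $c\mapsto\sum_\lambda c_\lambda g_\lambda$ is an isomorphism from $\{c:|c|_1<\infty\}$ onto $L^2(\Omega)$.

\emph{Step 4: proof of \textup{(iii)}.} Let $v=\sum_\lambda c_\lambda\psi_\lambda$ be a finite sum. For $f=\sum_\lambda c'_\lambda g_\lambda$, we have $(v,f)=Sc\cdot c'$. Taking the supremum over $\|f\|=1$ and using (ii), we see that $\|v\|$ is equivalent to $|Sc|_{-1}$. By Lemma~\ref{l:S}, it is then equivalent to $|c|_{-1}$. Finite sums are dense in $L^2(\Omega)$ by (i).
\end{proof}

\subsection{Error bounds}

\begin{theorem}[Optimal convergence]\label{t:error}
Under \eqref{e:ell}, the solutions of \eqref{e:pde} and \eqref{e:gal} satisfy, for every $H=H_J$ and $s=0,\dots,p+1$,
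\[
\|u-u_H\|_a+H^{-1}\|u-u_H\|\le CH^{s+1}\|f\|_s.
\]
Moreover, the residual lies in $L^2(\Omega)$, and $\|u-u_H\|_a\le CH\|f-\A u_H\|$.
\end{theorem}

\begin{proof}
C\'ea's lemma, \eqref{e:L1}, and \eqref{e:coef} give
\[
\|u-u_H\|_a\le C\sum_{j>J}|c_j|\le CH^{s+1}\|f\|_s.
\]
The $L^2$-bound follows by the Aubin--Nitsche argument, using the case $s=0$ for the dual problem. For the last claim, apply the case $s=0$ to the source $f-\A u_H$, whose Galerkin solution is zero.
\end{proof}

\begin{remark}[Choice of parameters]
The parameter $\ell$ is chosen once, according to \eqref{e:ell}. To increase the accuracy, one adds further levels and keeps all existing functions. Since $\A$ is an isomorphism, the rate $N^{-(s+1)/d}$ is the order of the Kolmogorov width of the unit ball of $H^s(\Omega)$ in $H^{-1}(\Omega)$. It is therefore optimal among linear spaces. Note that the smoothness of $f$ is measured piecewise on $\T_0$ here, whereas \cite{FHKP24} measures it piecewise on the mesh of size $H$.
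\end{remark}

\subsection{Nonlinear approximation}
The same basis serves sources with singularities, for which uniform refinement loses order.

\begin{theorem}[Best $n$-term approximation]\label{t:nterm}
Let $1\le\tau\le2$ and $\vartheta=1/\tau-1/2$, and let $s$ be an integer with $d\vartheta<s\le p+1$. For $f\in W^{s,\tau}(\Omega)$ and every $n\ge1$, there is a linear combination $u_n$ of at most $n$ wavelets with
\[
\|u-u_n\|_a\le C_{\ell,\tau}\,n^{-(s+1)/d}\|f\|_{W^{s,\tau}(\Omega)}.
\]
Here $C_{\ell,\tau}$ depends only on $\ell$, $\tau$, $\kappa$, $d$, $p$, and $\T_0$.
\end{theorem}

\begin{proof}
Normalize $f$ and put $t=s+1-d\vartheta\in(1,p+2]$. By \eqref{e:mom} and \eqref{e:poinc}, the load vector satisfies $|y_\lambda|\le CH_j\|(1-\Pi_{j-1})f\|_{\omega_\lambda}$ for $\lambda\in\I_j$. The Sobolev embedding and the Bramble--Hilbert lemma give
\[
\|f-\Pi_Tf\|_T\le C_{\ell,\tau}H_T^{s-d\vartheta}|f|_{W^{s,\tau}(T)}.
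\]
Since $\tau\le2$ and the patches of one level have overlap at most $C\ell^d$, we obtain $\sup_j2^{jt}\|y_j\|_{l^\tau}\le C_{\ell,\tau}$.

We show that $S^{-1}$ is bounded in this norm. Let $\beta\le C$ bound the spectra of all $S_{jj}$, and expand, as in \cite{DMS84},
\[
S_{jj}^{-1}=\beta^{-1}\sum_{m\ge0}(1-S_{jj}/\beta)^m.
\]
The $m$-th power has at most $C(m+1)^d\ell^d$ nonzero entries per row and column, each bounded by $(1-1/(4\beta))^m$. By Schur's test, $S_{jj}^{-1}$ has norm at most $C\ell^d$ on $l^\tau$. In the same way, \eqref{e:offd} shows that $S_{jk}$ has norm at most $C\ell^d(2^dq)^{|j-k|}$ on $l^\tau$ for $j\ne k$. Hence $D^{-1}E$ has norm at most $C\ell^{2d}q\le1/2$ in the weighted norm, and the Neumann series gives
\[
\|c_j\|_{l^\tau}\le C_{\ell,\tau}2^{-jt}.
\]

The rest is a standard selection argument; cf.~\cite{DeV98}. Keep all coefficients of levels up to $J$, and the $\lfloor2^{Jd}m^{-2}\rfloor$ largest ones of level $J+m$ for $m\ge1$. This retains at most $C2^{Jd}$ terms. Removing the $i$ largest entries of a vector leaves a Euclidean norm of at most $(i+1)^{-\vartheta}$ times its $l^\tau$-norm. The energy error is therefore bounded by
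\[
C_{\ell,\tau}\sum_{m\ge1}2^{-(J+m)t}\big(2^{Jd}m^{-2}\big)^{-\vartheta}\le C_{\ell,\tau}2^{-J(s+1)}.
\]
Choose $J$ maximal with $C2^{Jd}\le n$. If there is no such $J$, take $u_n=0$.
\end{proof}

\section{Implementation and complexity}\label{s:impl}

For $\lambda\in\I_j$, let $\Sigma_\lambda$ be the sphere $\{|x-x_\lambda|=R_j\}$. By a volume comparison, for $i\ge j$ there are at most
\[
C\ell^d\,2^{(i-j)(d-1)}
\]
elements of $\T_i$, and at most as many points $x_\mu$ with $\mu\in\I_i$, within distance $5\ell H_i$ of $\Sigma_\lambda$. The sum of these numbers over all $\lambda$ and $i$ with $|\lambda|\le i\le k$ is bounded by
\begin{equation}\label{e:count}
C\ell^d\sum_{i=0}^k\sum_{j=0}^i2^{jd}\,2^{(i-j)(d-1)}\le C\ell^d\,2^{kd}.
\end{equation}

\subsection{Sparsity of the Galerkin matrix}

\begin{theorem}[Sparsity and conditioning]\label{t:sparse}
The matrix $S_H=(a(\psi_\lambda,\psi_\mu))_{|\lambda|,|\mu|\le J}$ has at most $C\ell^dN$ nonzero entries, and its condition number is at most $C$.
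\end{theorem}

\begin{proof}
The condition number is bounded by \eqref{e:spec}. Let $j=|\lambda|\le i=|\mu|$, and suppose that $x_\mu$ has distance more than $5\ell H_i$ from $\Sigma_\lambda$. If $x_\mu$ lies outside the sphere, the two supports are disjoint. If it lies inside, then $i>j$, and $\delta_\lambda>3\ell H_i\ge(\ell+1)H_{i-1}$ on $\omega_\mu$. By \eqref{e:Z}, the patch $\omega_\mu$ is then covered by elements of $\M_\lambda$ of level at most $i-1$. Since $\Pi_{i-1}\psi_\mu=0$, we have $\psi_\mu\in\W_\lambda$. In both cases, $a(\psi_\lambda,\psi_\mu)=0$. The remaining pairs are counted by \eqref{e:count}.
\end{proof}

\subsection{A solver of linear cost}
Assembling the Galerkin load vector directly would take order $NJ$ operations. We avoid this by collocation, that is, by expanding $\Pi_Jf$ in the projected sources; cf.~\cite{HP23}. We count arithmetic operations on real numbers, and regard $S_H$ and the piecewise polynomials $\Pi_kg_\lambda$, $|\lambda|\le k\le J$, as precomputed.

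We need one external result, the optimality of the BPX preconditioner for the Laplacian \cite{BPX90,Osw94}. Let $\Lambda_{i,z}$ be the hat functions of the interior vertices $z$ of $\T_i$, and let $\mathcal S_i$ be their span. Then, uniformly in $k$ and $r\in L^2(\Omega)$,
\[
\sum_{i=0}^kH_i^{2-d}\sum_z(r,\Lambda_{i,z})^2\quad\text{is equivalent to}\quad\sup_{v\in\mathcal S_k}\frac{(r,v)^2}{\|\nabla v\|^2}.
\]
As in \cite{BLP97}, define a symmetric operator $B_k$ on $\Pp_k$ by
\[
(B_kr,r)=H_k^2\|r\|^2+\sum_{i=0}^kH_i^{2-d}\sum_z(r,\Lambda_{i,z})^2.
\]
It is applied in $C2^{kd}$ operations, and
\begin{equation}\label{e:B}
C^{-1}\|r\|_{H^{-1}}^2\le(B_kr,r)\le C\|r\|_{H^{-1}}^2,\qquad r\in\Pp_k.
\end{equation}
For the lower bound, split a test function into its Scott--Zhang interpolant in $\mathcal S_k$ and the remainder. For the upper bound, test $r$ with $\sum_{T\in\T_k}\B_Tr$ to get $H_k\|r\|\le C_{\rm b}\|r\|_{H^{-1}}$.

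\begin{theorem}[Linear complexity]\label{t:solver}
There is a linear algorithm $K_H$ that maps $\Pi_Jf$ to coefficients $\tilde c\in\mathbb R^N$, uses at most $C\ell^dN$ operations and stored numbers, and satisfies
\[
\Big\|u-\sum_{|\lambda|\le J}\tilde c_\lambda\psi_\lambda\Big\|_a\le CH^{s+1}\|f\|_s,\qquad s=0,\dots,p+1.
\]
Moreover, the operator $K_H^*S_HK_H\Pi_J$ can be applied at the same cost, and
\[
\|\A^{-1}-K_H^*S_HK_H\Pi_J\|_{L^2(\Omega)\to L^2(\Omega)}\le CH.
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the collocation operator.} For a vector $\xi$ indexed by $\{|\lambda|\le k\}$, put $F_k\xi=\Pi_k\sum_{j\le k}G_j\xi_j$. The function $\Pi_kg_\lambda$ is a sum of polynomials on the elements of $\M_\lambda$ of level at most $k$ and on the elements of $\T_k$ that meet $Z_{\lambda,k}$. By \eqref{e:whit}, \eqref{e:Z}, and \eqref{e:count}, there are at most $C\ell^d2^{kd}$ such pieces in total. To apply $F_k$, we accumulate the pieces on each level and then pass the sums from parents to children. Hence $F_k$ and its adjoint cost $C\ell^d2^{kd}$ operations.

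For $v=\sum_{j\le k}\Psi_j\xi_j$, we have $\|v\|_a\le\|\A v\|_{H^{-1}}\le\sqrt\kappa\|v\|_a$. By \eqref{e:L3}, we also have $\|\A v-F_k\xi\|_{H^{-1}}\le Cq|\xi|$. With \eqref{e:spec}, this yields
\begin{equation}\label{e:F}
\tfrac14|\xi|\le\|F_k\xi\|_{H^{-1}}\le C|\xi|.
\end{equation}
Counting dimensions, we see that $F_k$ is a bijection onto $\Pp_k$.

\emph{Step 2: accuracy of collocation.} Let $\hat c^k=F_k^{-1}\Pi_kf$. Let $c$ be the exact coefficient sequence of $u$, and $c^{\le k}$ its truncation after level $k$. Then
\[
F_k(\hat c^k-c^{\le k})=\sum_{j>k}G_jc_j-(1-\Pi_k)f+\sum_{j\le k}(1-\Pi_k)G_jc_j.
\]
Each of the three terms is bounded in $H^{-1}$ by $CH_k^{s+1}\|f\|_s$. For the first, use \eqref{e:L1} and \eqref{e:coef}. For the second, use \eqref{e:dual} and \eqref{e:BH}. For the third, use \eqref{e:L3}, \eqref{e:coef}, and $2^{s+1}q\le1/2$. Extending vectors by zero, we conclude from \eqref{e:F} and \eqref{e:coef} that
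\[
|\hat c^k-c|\le CH_k^{s+1}\|f\|_s.
\]

\emph{Step 3: nested iteration.} By \eqref{e:B} and \eqref{e:F}, the spectrum of $F_k^*B_kF_k$ lies in $[\beta^{-1},\beta]$ for some $\beta\le C$ independent of $k$. Hence a fixed number $\nu\le C$ of steps
\[
\xi\leftarrow\xi+\beta^{-1}F_k^*B_k(\Pi_kf-F_k\xi)
\]
reduces $|\xi-\hat c^k|$ by the factor $2^{-(p+3)}$. Start with $\tilde c^{-1}=0$. For $k=0,\dots,J$, obtain $\tilde c^k$ from $\tilde c^{k-1}$ by $\nu$ such steps. The errors $e_k=|\tilde c^k-c|$ satisfy
\[
e_{-1}\le C\|f\|,\qquad e_k\le2^{-(p+3)}e_{k-1}+CH_k^{s+1}\|f\|_s.
\]
Since $s+1\le p+2$, induction gives $e_J\le CH^{s+1}\|f\|_s$. By \eqref{e:spec}, the vector $\tilde c=\tilde c^J$ has the asserted accuracy. Work and storage are bounded by $\sum_{k\le J}C\ell^d2^{kd}\le C\ell^dN$.

\emph{Step 4: the solution operator.} Let $f,f'\in L^2(\Omega)$ have the solutions $u,u'$ and the computed approximations $\tilde u,\tilde u'$. Then
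\[
(\A^{-1}f,f')=a(u,u'),\qquad(K_H^*S_HK_H\Pi_Jf,f')=a(\tilde u,\tilde u').
\]
By the case $s=0$, these differ by at most $CH\|f\|\|f'\|$. The adjoint $K_H^*$ is applied by transposing the linear steps of $K_H$ and running them backwards, and $S_H$ is sparse by Theorem~\ref{t:sparse}.
\end{proof}

\subsection{Finite patch problems}
Once $H=H_J$ is fixed, the grading may be stopped at level $J$. For $|\lambda|\le J$, let $\psi_\lambda^J$ be the element of least energy in $b_\lambda+\W_\lambda^J$, where
\[
\W_\lambda^J=\{w\in\W_\lambda:w=0\text{ on }Z_{\lambda,J}\}.
\]
This is an ordinary LOD corrector problem on a finite mesh. By \eqref{e:count}, all these problems together have at most $C\ell^dN$ constraints.

\begin{theorem}[Truncated grading]
The a priori bound of Theorem~\ref{t:error} and both statements of Theorem~\ref{t:sparse} remain valid when each $\psi_\lambda$ is replaced by $\psi_\lambda^J$.
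\end{theorem}

\begin{proof}
Let $\lambda\in\I_j$ and $z=\psi_\lambda-b_\lambda$. Both $\psi_\lambda$ and $\psi_\lambda^J$ are $a$-orthogonal to $\W_\lambda^J$. Thus $\psi_\lambda^J$ is the best approximation of $\psi_\lambda$ in $b_\lambda+\W_\lambda^J$.

Let $\chi$ be the function of $\delta_\lambda$ that equals $1$ for $\delta_\lambda\le(\ell+1)H$, equals $0$ for $\delta_\lambda\ge(\ell+2)H$, and is affine in between. Put $w=\chi z-\sum_{T\in\M_\lambda}\B_T(\chi z)$. By \eqref{e:Z}, we have $z-w\in\W_\lambda^J$. By \eqref{e:whit}, the elements on which $\chi\not\equiv0$ have $H_T\le H$ and lie in $\{\delta_\lambda\le(\ell+3)H\}$. Since $\ell\ge6$, we have $b_\lambda=0$ and $\varrho_\lambda\ge(4/3)^{J-j+1}$ on this set. Hence \eqref{e:poinc}, \eqref{e:bubble}, and Lemma~\ref{l:decay} give
\[
\|\psi_\lambda-\psi_\lambda^J\|_a\le\|w\|_a\le C\|\nabla\psi_\lambda\|_{\omega_\lambda\cap\{\delta_\lambda\le(\ell+3)H\}}\le Cq^{2(J-j+1)}.
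\]
The patches of one level have overlap at most $C\ell^d$, and $\ell^{d/2}q\le1$. For every vector $c$, it follows that
\[
\Big\|\sum_{|\lambda|\le J}c_\lambda(\psi_\lambda-\psi_\lambda^J)\Big\|_a\le C\sum_{j\le J}q^{J-j+1}|c_j|.
\]
The right-hand side is at most $Cq|c|$, so the condition number stays bounded by \eqref{e:spec}. For the coefficients of $u$, it is at most $CH^{s+1}\|f\|_s$ by \eqref{e:coef}. C\'ea's lemma and duality then give the error bound. Finally, the truncated functions still satisfy \eqref{e:mom}, so the proof of Theorem~\ref{t:sparse} applies with $\W_\lambda^J$ in place of $\W_\lambda$.
\end{proof}

\begin{remark}[Offline work]
Every point of $\Omega$ lies in at most $C\ell^d$ patches per level. The patch problems therefore have total volume $O(|\log H|)$ in every dimension. The corresponding figure is $O(|\log H|^d)$ for the LOD, and $O(|\log H|^{d-1})$ for the SLOD under its stability assumption.
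\end{remark}

\begin{thebibliography}{GMPZ24}

\bibitem[Agm82]{Agm82} S.~Agmon. \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}. Princeton University Press, 1982.

\bibitem[AHP21]{AHP21} R.~Altmann, P.~Henning, and D.~Peterseim. Numerical homogenization beyond scale separation. \emph{Acta Numer.}, 30:1--86, 2021.

\bibitem[Alp93]{Alp93} B.~K. Alpert. A class of bases in $L^2$ for the sparse representation of integral operators. \emph{SIAM J. Math. Anal.}, 24:246--262, 1993.

\bibitem[Bau13]{Bau13} R.~Bauerschmidt. A simple method for finite range decomposition of quadratic forms and Gaussian fields. \emph{Probab. Theory Related Fields}, 157:817--845, 2013.

\bibitem[BL11]{BL11} I.~Babu\v{s}ka and R.~Lipton. Optimal local approximation spaces for generalized finite element methods with application to multiscale problems. \emph{Multiscale Model. Simul.}, 9:373--406, 2011.

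\bibitem[BLP97]{BLP97} J.~H. Bramble, R.~D. Lazarov, and J.~E. Pasciak. A least-squares approach based on a discrete minus one inner product for first order systems. \emph{Math. Comp.}, 66:935--955, 1997.

\bibitem[BO00]{BO00} I.~Babu\v{s}ka and J.~E. Osborn. Can a finite element method perform arbitrarily badly? \emph{Math. Comp.}, 69:443--462, 2000.

\bibitem[BPX90]{BPX90} J.~H. Bramble, J.~E. Pasciak, and J.~Xu. Parallel multilevel preconditioners. \emph{Math. Comp.}, 55:1--22, 1990.

\bibitem[Dah96]{Dah96} W.~Dahmen. Stability of multiscale transformations. \emph{J. Fourier Anal. Appl.}, 2:341--361, 1996.

\bibitem[DeV98]{DeV98} R.~A. DeVore. Nonlinear approximation. \emph{Acta Numer.}, 7:51--150, 1998.

\bibitem[DKKP14]{DKKP14} S.~Dekel, G.~Kerkyacharian, G.~Kyriazis, and P.~Petrushev. Compactly supported frames for spaces of distributions associated with nonnegative self-adjoint operators. \emph{Studia Math.}, 225:115--163, 2014.

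\bibitem[DMS84]{DMS84} S.~Demko, W.~F. Moss, and P.~W. Smith. Decay rates for inverses of band matrices. \emph{Math. Comp.}, 43:491--499, 1984.

\bibitem[FHKP24]{FHKP24} P.~Freese, M.~Hauck, T.~Keil, and D.~Peterseim. A super-localized generalized finite element method. \emph{Numer. Math.}, 156:205--235, 2024.

\bibitem[FP20]{FP20} M.~Feischl and D.~Peterseim. Sparse compression of expected solution operators. \emph{SIAM J. Numer. Anal.}, 58:3144--3164, 2020.

\bibitem[GGS12]{GGS12} L.~Grasedyck, I.~Greff, and S.~Sauter. The AL basis for the solution of elliptic problems in heterogeneous media. \emph{Multiscale Model. Simul.}, 10:245--258, 2012.

\bibitem[GMPZ24]{GMPZ24} J.~C. Garay, H.~Mohr, D.~Peterseim, and C.~Zimmer. Hierarchical super-localized orthogonal decomposition method. arXiv:2407.18671, 2024.

\bibitem[HMP26]{HMP26} M.~Hauck, C.~Ma, and D.~Peterseim. Local approximation of $A$-harmonic functions and the super-localization conjecture. arXiv:2610.25230, 2026.

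\bibitem[HP23]{HP23} M.~Hauck and D.~Peterseim. Super-localization of elliptic multiscale problems. \emph{Math. Comp.}, 92:981--1003, 2023.

\bibitem[Jin26]{Jin26} Jin. Local approximation widths for elliptic equations with measurable coefficients. Preprint, 2026; as cited in \cite{HMP26}.

\bibitem[Mai21]{Mai21} R.~Maier. A high-order approach to elliptic multiscale problems with general unstructured coefficients. \emph{SIAM J. Numer. Anal.}, 59:1067--1089, 2021.

\bibitem[MP14]{MP14} A.~M{\aa}lqvist and D.~Peterseim. Localization of elliptic multiscale problems. \emph{Math. Comp.}, 83:2583--2603, 2014.

\bibitem[OS19]{OS19} H.~Owhadi and C.~Scovel. \emph{Operator-Adapted Wavelets, Fast Solvers, and Numerical Homogenization}. Cambridge University Press, 2019.

\bibitem[Osw94]{Osw94} P.~Oswald. \emph{Multilevel Finite Element Approximation: Theory and Applications}. Teubner, 1994.

\bibitem[Owh17]{Owh17} H.~Owhadi. Multigrid with rough coefficients and multiresolution operator decomposition from hierarchical information games. \emph{SIAM Rev.}, 59:99--149, 2017.

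\bibitem[SSO21]{SSO21} F.~Sch\"afer, T.~J. Sullivan, and H.~Owhadi. Compression, inversion, and approximate PCA of dense kernel matrices at near-linear computational complexity. \emph{Multiscale Model. Simul.}, 19:688--730, 2021.

\bibitem[Ye26]{Ye26} C.~Ye. An order-one lower bound on the error of scalable generalized multiscale finite element space constructions. arXiv:2607.13888, 2026.

\end{thebibliography}

\end{document}
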